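# The Calderón problem with local data and rough coefficients on arbitrary Riemannian manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on any smooth compact connected Riemannian manifold with boundary, of dimension $n\ge2$, Cauchy data on an arbitrary open piece of the boundary determine a connection of class $L^{2n}$ and a potential of class $L^{2n/3}$, up to gauge. The coefficients may be complex matrices of any size. This solves the local data Calderón problem for bounded electric and magnetic potentials and for Lipschitz conductivities. It also gives the density of products of solutions on every such manifold. The main tool is a weighted estimate on the product of the manifold with itself, derived from a virial identity for $\Delta_x-\Delta_y$.

## 1. Results

Let $(\mathcal M,g)$ be a smooth Riemannian manifold without boundary, of dimension $n\ge2$. Let $\Omega\Subset\mathcal M$ be a connected open set with Lipschitz boundary, and let $\Gamma\subset\partial\Omega$ be **any** nonempty relatively open set. This includes all bounded Lipschitz domains in $\mathbb R^n$ and all compact connected manifolds with smooth boundary.

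For a 1-form $A$ and a function $Q$ with values in $\mathbb C^{N\times N}$, let $L_{A,Q}$ be the operator with bilinear form
$$\mathfrak a(u,v)=\int_\Omega\big(\langle du+Au,\;dv-A^\top v\rangle_g+Qu\cdot v\big)\,dV_g .$$
For $N=1$, $L_{iA,q}$ is the magnetic Schrödinger operator. Let $H^1_\Gamma$ be the closure in $H^1(\Omega;\mathbb C^N)$ of the smooth functions vanishing near $\partial\Omega\setminus\Gamma$. The *local Cauchy data* of an operator $L$ with form $\mathfrak a$ are
$$\mathcal C^\Gamma(L)=\big\{\big(u|_{\partial\Omega},\ \mathfrak a(u,\cdot)|_{H^1_\Gamma}\big):\ u\in H^1_\Gamma,\ Lu=0\big\}.$$
Thus Dirichlet data are supported in $\Gamma$ and Neumann data are observed on $\Gamma$. Zero may be a Dirichlet eigenvalue.

**Theorem 1.** *Let $A_1,A_2\in L^{2n}(\Omega)$ and $Q_1,Q_2\in L^{2n/3}(\Omega)$. Suppose $\mathcal C^\Gamma(L_{A_1,Q_1})=\mathcal C^\Gamma(L_{A_2,Q_2})$. Then there is a matrix function $U$, with $U^{\pm1}\in W^{1,2n}(\Omega)$ and $U|_\Gamma=I$, such that*
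$$A_1=U^{-1}A_2U+U^{-1}dU,\qquad Q_1=U^{-1}Q_2U .$$
*If $A_1=A_2$, then $U=I$.*

**Corollary 2.** *For scalar equations, the local Cauchy data on $\Gamma$ determine:*

1. *$dA$ and $q$ in $L_{iA,q}$, for complex $A\in L^{2n}(\Omega)$ and $q\in L^{2n/3}(\Omega)$;*
2. *$\gamma$ in $-\operatorname{div}_g(\gamma\nabla\,\cdot)$, for $\gamma\in W^{1,2n}(\Omega)$ positive on $\overline\Omega$;*
3. *$b$ in $-\Delta_g+b\cdot\nabla$, for vector fields $b\in L^{2n}(\Omega)$.*

**Corollary 3.** *Let $L_1,L_2$ be any two operators as in Corollary 2(1). The products $u_1u_2$, with $u_j\in H^1_\Gamma$ and $L_ju_j=0$, span a dense subspace of $L^{2n/(2n-3)}(\Omega)$, and hence of $L^1(\Omega)$.*

### Previous results

*Partial data under geometric conditions.* For $n\ge3$, the results of [KSU, DKSU1] need measurement sets adapted to a limiting Carleman weight. Under such conditions the regularity was lowered to Hölder magnetic potentials [KnS], to conductivities with about $3/2$ derivatives [KU2], and to $q\in L^{n/2}$ with $A=0$ [CT].

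Selim [S] treated $A\in W^{1,n}\cap L^\infty$ and $q\in L^n$ on simply connected admissible manifolds. He used Dirichlet data on the whole boundary, Neumann data near the front face, and known $A|_{\partial\Omega}$. He asked for a partial data result for $A\in L^\infty$. Corollary 2 answers this question and removes all of these restrictions.

*Arbitrary $\Gamma$.* The problem for bounded potentials is discussed in the survey [KS]. For $n=2$ and more regular coefficients it was solved in [IUY, GT]. For $n\ge3$, the best results are from 2026:

- Uhlmann and Wang [UW] recovered a potential near a strictly convex boundary point in dimension three.
- OpenAI recovered a smooth metric [OA1], and a smooth metric together with a smooth unitary connection of rank two [OA2], from any boundary patch. These results allow no potential.
- Chen, Jiang, Liu and Tao [CJLT1] recovered a smooth real potential on any given compact manifold from the Dirichlet-to-Neumann map.

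*Density of products.* With local data this was known for the Euclidean Laplacian [DKSU2] and for real-analytic backgrounds [BLU]. The authors of [BLU] note that the method of [OA1, OA2] does not appear to give it.

### What is new

To my knowledge, Theorem 1 is the first result for arbitrary $\Gamma$ and $n\ge3$ that covers all bounded potentials, even for the Euclidean ball with $A=0$. The same is true of Corollary 2(2) for Lipschitz conductivities. Theorem 1 also covers any rank and needs no self-adjointness. Corollary 3 removes analyticity from [BLU]. Corollary 2(1) appears to be new even for full Euclidean data with $n\ge3$, where $A$ had to be bounded [KU1] or small [Ha].

The metric is known and smooth here, and we do not reach the scale-invariant classes $A\in L^n$, $Q\in L^{n/2}$. For full Euclidean data, rougher conductivities are known to be determined [CJLT2], although uniqueness fails for bounded measurable ones [OA3].

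### Method

We take the overall scheme from [OA1, OA2]. One forms a mixed Green kernel that solves the first equation in $x$ and the second in $y$, writes it in frames of solutions, and continues it toward the diagonal. Those papers control the continuation by spherical-harmonic estimates and jets of smooth solutions.

We replace that step by Proposition 4.2, which tolerates unbounded first-order terms. It shows that the singularity of the kernel on the diagonal is weaker than a dipole. The coefficient of the remaining monopole is the gauge transformation. The identity behind the estimate is an analogue of the interaction Morawetz, or bilinear virial, identity of dispersive equations (see [PV]).

The only results used without proof are standard elliptic theory, standard Riemannian geometry, and Hörmander's Carleman estimate.

## 2. Preliminaries

In a chart, $B(x,r)$ is a Euclidean ball, $B_r=B(0,r)$, $g_0$ is the Euclidean metric, and $\partial$ denotes coordinate derivatives. For a pair of points we write $t=|x-y|$. Unlabelled norms are $L^2$ norms, and a subscript that is a set gives the domain.

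### Frames

Call an operator on $\mathbb C^N$-valued functions *admissible* if it has the form
$$Lu=-\operatorname{div}(\nabla u+\alpha u)+\beta\cdot\nabla u+qu,\qquad \alpha,\beta\in L^{2n}_{loc},\quad q\in L^{2n/3}_{loc},$$
with matrix coefficients. Its form is $\int\langle\nabla u+\alpha u,\nabla v\rangle+(\beta\cdot\nabla u+qu)\cdot v$. The transpose $L^\top$ is admissible, and so is $L_{A,Q}$. Solutions are understood in $H^1_{loc}$. Multiplication by $W^{1,2n}_{loc}$ functions preserves $H^{\pm1}_{loc}$.

A *drift operator* is $D=-\Delta_g+b\cdot\nabla$ with matrix-valued $b\in L^{2n}$. Since $2n>n$, the usual $L^p$ bootstrap shows that solutions of $Du=0$ lie in $W^{2,2n}_{loc}\subset C^1$. They satisfy
$$|u(x)|+r|\partial u(x)|\le Cr^{-n/2}\|u\|_{B(x,r)},\tag{2.1}$$
uniformly for balls in a compact part of the chart.

**Lemma 2.1.** *Near any point, an admissible $L$ has a* frame: *a matrix function $e$ with $e^{\pm1}\in W^{1,2n}$ and $Le=0$. Moreover $L(eu)=eDu$ for a drift operator $D$.*

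*Proof.* Rescale a small ball to unit size. Then $\alpha,\beta$ are small in $L^{2n}$ and $q$ is small in $L^{2n/3}$. Since $W^{1,2n}\subset L^\infty$ and $L^{2n/3}\subset W^{-1,2n}$, the operator $L+\Delta_g:W^{1,2n}\to W^{-1,2n}$ has small norm. Also $\Delta_g:W^{1,2n}_0\to W^{-1,2n}$ is invertible. A Neumann series gives a solution $e$ close to $I$ in $W^{1,2n}$. The product rule gives the last claim with $b=e^{-1}((\beta-\alpha)e-2\nabla e)$. ∎

### Propagation of smallness

A smooth real function $\varphi$ is a *Carleman weight* at a point if $d\varphi\ne0$ and $\operatorname{Hess}_g\varphi$ has positive trace on every 2-plane containing $\nabla\varphi$. This is Hörmander's subellipticity condition. It is conformally invariant, since the term added to the Hessian by a conformal change has zero trace on these planes.

If the condition holds on a compact set, then for $v\in H^2$ supported there and large $\tau$,
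$$\tau^3\|v\|^2+\tau\|\partial v\|^2+\tau^{-1}\|\partial^2v\|^2\le C\|e^{\tau\varphi}\Delta_g(e^{-\tau\varphi}v)\|^2.\tag{2.2}$$
See [Hö, §8.3].

**Estimate (2.2) remains true with any drift operator in place of $\Delta_g$.** Indeed, put $w=\nabla v-\tau v\nabla\varphi$. The embedding $W^{1,1}\subset L^{n/(n-1)}$, applied to $|w|^2$, gives
$$\|bw\|^2\le C\|b\|_{L^{2n}}^2\big(\tau\|w\|^2+\tau^{-1}\|\partial w\|^2\big).$$
Split $b$ into a part that is small in $L^{2n}$ and a bounded part. Both are absorbed for large $\tau$.

We say that nested open sets $X_0\subset X_1\subset X_2$ *have exponent $\theta$* if, for every drift operator, there is $C$ such that all solutions in $L^2(X_2)$ satisfy
$$\|u\|_{X_1}\le C\|u\|_{X_0}^\theta\|u\|_{X_2}^{1-\theta}.$$
The constant may depend on the drift. The exponent may not.

**Lemma 2.2.** *Let $X_0\subset X_2$ and $Z\Subset X_2$ be open, let $\varphi$ be a Carleman weight on $\overline Z$, and let $a_2<a_1<a_0$. Suppose $\varphi<a_0$ on $\overline Z$ and $\varphi<a_2$ on $\partial Z\setminus X_0$. Put $X_1=X_0\cup(Z\cap\{\varphi>a_1\})$. Then $X_0,X_1,X_2$ have exponent $(a_1-a_2)/(a_0-a_2)$.*

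*Proof.* Apply (2.2) for $D$ to $e^{\tau\varphi}\chi u$, where $\chi=1$ on $\overline Z$ and $\chi$ is supported very near $\overline Z$. Bounding the commutator by (2.1) gives
$$e^{\tau a_1}\|u\|_{X_1}\le C\big(e^{\tau a_0}\|u\|_{X_0}+e^{\tau a_2}\|u\|_{X_2}\big).$$
This holds for large $\tau$, and hence for all $\tau\ge0$ after increasing $C$. Optimize in $\tau$. ∎

The function $|x-o|^{-1}$ is a Carleman weight for $g_0$, the relevant trace being $|x-o|^{-3}$. It remains one on $B(o,r_2)\setminus\{o\}$ if $|g-g_0|+r_2|\partial g|$ is less than a small dimensional constant there. In that case, concentric balls of radii $r_0<r_1<r_2$ have every exponent
$$\theta<\frac{r_1^{-1}-r_2^{-1}}{r_0^{-1}-r_2^{-1}}.\tag{2.3}$$
In particular, drift operators have unique continuation from open sets. By Lemma 2.1, so do admissible operators.

### Bisolutions

Fix drift operators $D_1,D_2$ with drifts $b_1,b_2$. A *bisolution* is a continuous matrix function $F(x,y)$ whose columns solve $D_1u=0$ in $x$ and whose rows solve $D_2u=0$ in $y$. We write $D_1F$ and $D_2F$ for these two actions. Applying (2.1) in both variables gives
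$$|F(x,y)|+r|\partial F(x,y)|\le Cr^{-n}\|F\|_{B(x,r)\times B(y,r)}.\tag{2.4}$$
Hence $L^2$ limits of bisolutions are bisolutions. Adding the two equations shows that $F\in H^2_{loc}$. Unique continuation in each variable gives unique continuation for bisolutions.

## 3. Extension of bisolutions

The first lemma is a version of the common-basis argument for separately analytic functions [Z], which is also used in [OA1].

**Lemma 3.1.** *Let $X_0\subset X_1\subset X_2$ and $Y_0\subset Y_1\subset Y_2$ be nonempty bounded connected open sets, with exponents $\theta,\theta'$ such that $\theta+\theta'>1$. Let $F$ be a bounded bisolution on $(X_0\times Y_2)\cup(X_2\times Y_0)$. Then some bisolution on $X_1\times Y_1$ agrees with $F$ on $(X_0\times Y_1)\cup(X_1\times Y_0)$.*

*Proof.* Let $\mathcal H\subset L^2(X_2)$ be the Hilbert space of solutions of $D_1u=0$. The restriction $R:\mathcal H\to L^2(X_0)$ is an injective contraction. Let $\pi_j$ be the spectral projection of $R^*R$ onto $(4^{-j-1},4^{-j}]$, so that $\sum_{j\ge0}\pi_j=I$. For $y\in Y_2$ define, column by column,
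$$F_j(\cdot,y)=\pi_j(R^*R)^{-1}R^*\big(F(\cdot,y)|_{X_0}\big).$$
The operator applied here has norm at most $2^{j+1}$. It acts only on $x$ and the left matrix index, so $F_j$ is a bisolution on $X_2\times Y_2$. For $y\in Y_0$ we have $F_j=\pi_jF$. Therefore
$$\|F_j\|_{X_2\times Y_2}\le C2^j,\qquad \|F_j\|_{X_2\times Y_0}\le C.$$

The interpolation inequality in $y$ and Hölder's inequality in $x$ give $\|F_j\|_{X_2\times Y_1}\le C2^{j(1-\theta')}$. On the range of $\pi_j$ we have $\|u\|_{X_0}\le2^{-j}\|u\|_{X_2}$. The interpolation inequality in $x$ then gives
$$\|F_j\|_{X_1\times Y_1}\le C2^{j(1-\theta-\theta')}.$$
So $\sum F_j$ converges to a bisolution on $X_1\times Y_1$. It equals $F$ on $X_1\times Y_0$, and on $X_0\times Y_1$ by unique continuation in $y$. ∎

Say that a smooth real function $\Theta(x,y)$ *splits* at $z=(x_0,y_0)$ if there are Carleman weights $\varphi_1$ at $x_0$ and $\varphi_2$ at $y_0$ such that
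$$\Theta(x,y)-\varphi_1(x)-\varphi_2(y)$$
has a nondegenerate local minimum at $z$. This property is conformally invariant. It persists under small changes of $z$ and $C^1$-small changes of $g$, since one can add small linear functions to $\varphi_1,\varphi_2$.

**Lemma 3.2.** *Let $\rho(x,y)$ be the distance function of a Riemannian metric, at a pair of distinct points joined by a unique minimizing geodesic. Suppose the sectional curvatures along it are at most $-\kappa<0$, where $\kappa\rho^2\le1$. Then*
$$5\operatorname{Hess}\rho\big((\xi,\xi'),(\xi,\xi')\big)\ge\rho^{-1}|(\xi-\Pi\xi')^\perp|^2+\kappa\rho\big(|\xi^\perp|^2+|\xi'^\perp|^2\big).\tag{3.1}$$
*Here $\Pi$ is parallel transport from $y$ to $x$, and $\perp$ denotes the component normal to the geodesic. In particular, $\rho$ splits at this pair.*

*Proof.* Let $J$ be the normal Jacobi field with end values $\xi^\perp,\xi'^\perp$. By the second variation formula, the Hessian is at least $\int_0^\rho(|J'|^2+\kappa|J|^2)$. We have $|(\xi-\Pi\xi')^\perp|^2\le\rho\int|J'|^2$. At either endpoint, $|J|^2\le2\rho^{-1}\int|J|^2+2\rho\int|J'|^2$. These bounds give (3.1).

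For the last claim put $c=\kappa\rho/5$. Choose $\varphi_1$ with differential $d_x\rho$ and Hessian $c|\xi^\perp|^2-\frac c4|\xi|^2$ at $x$, and choose $\varphi_2$ likewise at $y$. ∎

**Lemma 3.3.** *Suppose $\Theta$ splits at $z$. Then every bisolution defined near $z$ in $\{\Theta>\Theta(z)\}$ extends to a neighbourhood of $z$.*

*Proof.* Normalize $\varphi_1(x_0)=\varphi_2(y_0)=0$. Choose coordinates centred at $x_0$ and at $y_0$ in which $\varphi_1=x^1$ and $\varphi_2=y^1$. For small $\eta,\mu>0$ we have $\Theta-\Theta(z)\ge x^1+y^1$ on $\overline B_{2\eta}\times\overline B_{2\eta}$, and $\varphi=x^1-\mu|x|^2$ is a Carleman weight on $\overline B_{2\eta}$. For small $\epsilon>0$, set
$$X_0=B_{2\eta}\cap\{x^1>\epsilon+2\epsilon^3\},\qquad X_2=B_{2\eta}\cap\{x^1>-\epsilon-\epsilon^3\},$$
$$Z=B_\eta\cap\{-\epsilon<x^1<\epsilon+3\epsilon^3\}.$$
Lemma 2.2 applies with $a_0=\epsilon-\mu\epsilon^2/2$, $a_1=-\epsilon^3$ and $a_2=-\epsilon-\mu\epsilon^2/2$. The resulting exponent exceeds $1/2$. The set $X'=Z\cap\{\varphi>a_1\}$ is convex, contains $0$, and meets $X_0$.

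Make the same construction in $y$. The closure of $(X_0\times Y_2)\cup(X_2\times Y_0)$ lies in $\{x^1+y^1>0\}$. So Lemma 3.1 gives a bisolution on $X'\times Y'$. By unique continuation it equals the given one on the convex set $(X'\times Y')\cap\{x^1+y^1>0\}$. Finally, restrict to a neighbourhood of $z$ whose intersection with $\{\Theta>\Theta(z)\}$ is connected. ∎

**Lemma 3.4.** *Let $\mathcal O$ be an open set of pairs in a chart, and let $\Theta>c$ be smooth on $\mathcal O$. For $K\subset\mathbb R^n$ closed and $0<h\le\infty$, put*
$$S=\mathcal O\cap(K\times K)\cap\{t\le h\}.$$
*Suppose that:*

- *$S\cap\{\Theta\ge s\}$ is compact for every $s>c$;*
- *$\Theta$ splits at every point of $S$;*
- *$(x-y)\cdot\partial_x\Theta>0$ on $S\cap\{t=h\}$.*

*Then every bisolution $F$ on $\mathcal O\setminus S$ extends to $\mathcal O$.*

*Proof.* Put $\mathcal O_s=(\mathcal O\setminus S)\cup\{\Theta>s\}$. No component of $\mathcal O_s$ lies inside $S$: otherwise $\Theta$ would attain a maximum on it, whereas $d\Theta\ne0$ on $S$. So extensions to $\mathcal O_s$ are unique. They exist trivially for large $s$. Hence there is a least $s\ge c$ such that $F$ extends to $\mathcal O_s$. Suppose $s>c$.

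For each $z$ in the compact set $S\cap\{\Theta=s\}$, Lemma 3.3 gives a bisolution $F_z$ near $z$ that equals $F$ where $\Theta>s$. We check that it also equals $F$ off $S$. A point outside $S$ and close to $z$ has $x\notin K$, or $y\notin K$, or $t>h$. The last case occurs only if $t=h$ at $z$. In these three cases, move the point in the direction
$$(0,\partial_y\Theta(z)),\qquad(\partial_x\Theta(z),0),\qquad(x-y,0),$$
respectively. It stays outside $S$, and $\Theta$ increases at a rate bounded below. So it enters $\{\Theta>s\}$ while still close to $z$. By unique continuation, $F_z=F$ on $B(z,r_z)\cap\mathcal O_s$ for some $r_z>0$.

If $B(z,r_z/3)$ meets $B(z',r_{z'}/3)$ and $r_{z'}\le r_z$, the second ball lies in $B(z,r_z)$. It also meets $\{\Theta>s\}$, so $F_z=F_{z'}$ on it. Thus $F$ extends to the union of $\mathcal O_s$ and the balls $B(z,r_z/3)$. By compactness this union contains $\mathcal O_{s'}$ for some $s'<s$, a contradiction. ∎

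## 4. The weighted estimate

Throughout this section we assume
$$\|g-g_0\|_{C^{10}(B_4)}\le\epsilon_0,\tag{4.1}$$
where $\epsilon_0=\epsilon_0(n)$ is small. For large $\lambda$, put $E(x)=e^{\lambda/|x|}$ and $\tilde g=E^2g$ on $\{1/4<|x|<4\}$. Let $\rho$ be the $\tilde g$-distance, and set
$$\mathcal T_\lambda=\{(x,y):\tfrac12<|x|<3,\ t<\lambda^{-3}\},\qquad P=\tilde\Delta_x-\tilde\Delta_y,\qquad T_i=\partial_{x^i}+\partial_{y^i}.$$
On $\mathcal T_\lambda$ we have $E(x)\simeq E(y)$. Constants implicit in $\lesssim$, $\simeq$ and $O(\cdot)$ depend only on $n$.

**Lemma 4.1.** *For $\lambda\ge\lambda_0(n)$, the sectional curvatures of $\tilde g$ are at most $-c\lambda E^{-2}$. On $\mathcal T_\lambda$ off the diagonal, $\rho$ is smooth and is realized by a unique geodesic. With $E=E(x)$ and $\mu=\lambda/E$, we have*
$$\tfrac12Et\le\rho\le2Et,\quad |\partial^j\rho|\lesssim\rho t^{-j}\ \ (j=1,2),\quad|T\rho|\lesssim\lambda\rho,\quad(x-y)\cdot\partial_x\rho>0,\tag{4.2}$$
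$$\Pi=I+O(\lambda t),\qquad\rho\,\widetilde{\operatorname{Hess}}_x\rho(\xi,\xi)=(1+O(\lambda t))|\xi^\perp|_{\tilde g}^2,\tag{4.3}$$
$$|P\rho|\lesssim\mu^3\rho^2,\qquad|\tilde\nabla P\rho|_{\tilde g}\lesssim\mu^3\rho,\qquad|P^2\rho|\lesssim\mu^3.\tag{4.4}$$

*Proof.* Put $\phi=1/|x|$. For a 2-plane $\sigma$, the conformal change formula is
$$E^2K_{\tilde g}(\sigma)=K_g(\sigma)-\lambda\big(\operatorname{tr}_\sigma\operatorname{Hess}_g\phi+\lambda|(\nabla\phi)^{\perp\sigma}|^2\big).$$
For $g=g_0$ the bracket equals $(3s-2)|x|^{-3}+\lambda(1-s)|x|^{-4}$, where $s\in[0,1]$ is the squared length of the projection of $x/|x|$ onto $\sigma$. At $\lambda=12$ this is at least $|x|^{-3}$. A positive lower bound persists under (4.1), and the bracket is nondecreasing in $\lambda$. This proves the curvature bound.

Fix $x_0$ and write $x=x_0+\hat x/\lambda$. In the coordinates $\hat x$, the metric $\hat g=\mu(x_0)^2\tilde g$ has coefficients $e^{2\lambda(\phi(x)-\phi(x_0))}g_{ij}(x)$. On $|\hat x|<1$ these are uniformly elliptic and bounded in $C^{10}$, independently of $\lambda$ and $x_0$. Hence near the diagonal the squared $\hat g$-distance $\hat\rho^2$ is bounded in $C^6$, and
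$$\hat\rho^2=\hat g_{\hat y}(\hat x-\hat y,\hat x-\hat y)+O(\hat t^3),\qquad\hat t=\lambda t<\lambda^{-2}.$$
This gives (4.2) and (4.3). For the bound on $T\rho$, note that $(\partial_{\hat x}+\partial_{\hat y})\hat\rho^2$ still vanishes to second order on the diagonal.

Both $\hat\Delta_x\hat\rho^2$ and $\hat\Delta_y\hat\rho^2$ equal
$$2n-\tfrac23\widehat{\operatorname{Ric}}(\hat x-\hat y,\hat x-\hat y)+O(\hat t^3).$$
So $\hat P(\hat\rho^2)$ vanishes to third order on the diagonal. The gradients of $\hat\rho$ in $x$ and in $y$ both have length one, so $\hat P(\hat\rho^2)=2\hat\rho\,\hat P\hat\rho$. Therefore the derivatives of $\hat P\hat\rho$ of order $j\le2$ are $O(\hat\rho^{2-j})$. Now (4.4) follows from $\hat\rho=\mu(x_0)\rho$ and $P=\mu(x_0)^2\hat P$. ∎

From now on put
$$k=n-\tfrac12,\qquad\omega=(1-\delta/\rho)_+,\qquad\Psi=\rho^k\omega^4,$$
where $\delta>0$ is a parameter.

**Proposition 4.2.** *Let $b_1,b_2\in L^{2n}(B_4)$. There are $C$ and $\lambda_1$ such that, for all $\lambda\ge\lambda_1$, all $\delta>0$, and all $F\in H^2$ with compact support in $\mathcal T_\lambda$,*
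$$\lambda\iint\rho^k\omega\,t^{-2}|F|^2\,dx\,dy\le C\iint\Psi\,\big(|D_1F|^2+|D_2F|^2\big)\,dx\,dy.\tag{4.5}$$

*Proof.* By density we may assume that $F$ is smooth. Define
$$\mathcal E=\iint\rho^k\Big(\lambda\omega t^{-2}|F|^2+\lambda\omega^3|\partial F|^2+\lambda\omega^5t^2|\partial^2F|^2+\lambda^{-1}\omega^3t^{-2}|TF|^2\Big)dx\,dy.$$
In Steps 1–3 we prove
$$\mathcal E\lesssim\iint\Psi\big(|\Delta_{g,x}F|^2+|\Delta_{g,y}F|^2\big)dx\,dy.\tag{4.6}$$
For this we may take $F$ real and scalar. Put
$$f=(E(x)E(y))^{-(n-2)/2}F,\qquad\kappa=\lambda E(y)^{-2}.$$
Note that $\kappa\rho^2\lesssim\lambda t^2\ll1$. In Steps 1 and 2, all gradients, norms and integrals refer to the product metric $\tilde g\oplus\tilde g$. Set
$$\mathcal I=\int\Psi\big(|\tilde\Delta_xf|^2+|\tilde\Delta_yf|^2\big),\qquad\mathcal K=\int\kappa\rho^{k-2}\omega f^2.$$

**Step 1: the virial identity.** Let $\mathcal J(\xi,\xi')=(\xi,-\xi')$. This tensor is parallel, and $P=\operatorname{div}\mathcal J\nabla$. Put $Z=\mathcal J\nabla\rho$. The essential cancellation is
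$$Z\rho=|\nabla_x\rho|^2-|\nabla_y\rho|^2=0.$$

As a function of $\rho$, the weight $\Psi$ is $C^{3,1}$. On $\{\rho>\delta\}$ we have $\rho\omega'=1-\omega$, and so
$$\Psi'=\rho^{k-1}\omega^3\big(k\omega+4(1-\omega)\big)\simeq\rho^{k-1}\omega^3,$$
$$\Psi''=\rho^{k-2}\omega^2\big(k(k-1)\omega^2+8(k-1)\omega(1-\omega)+12(1-\omega)^2\big)\simeq\rho^{k-2}\omega^2.$$

The vector field $\mathcal J\nabla\Psi=\Psi'Z$ has divergence $P\Psi$. Integration by parts gives
$$\int Pf\,\Psi'Zf=-\int\operatorname{Hess}\Psi(\mathcal J\nabla f,\mathcal J\nabla f)+\frac12\int(P\Psi)\langle\mathcal J\nabla f,\nabla f\rangle,$$
$$\int Pf\,(P\Psi)f=-\int(P\Psi)\langle\mathcal J\nabla f,\nabla f\rangle+\frac12\int(P^2\Psi)f^2.$$
Combining these,
$$2\int\Big(\Psi''|Zf|^2+\Psi'\operatorname{Hess}\rho(\mathcal J\nabla f,\mathcal J\nabla f)\Big)=\frac12\int(P^2\Psi)f^2-\int Pf\,\big(2\Psi'Zf+(P\Psi)f\big).\tag{4.7}$$

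Since $Z\rho=0$,
$$P\Psi=\Psi'P\rho,\qquad P^2\Psi=\Psi'P^2\rho+2\Psi''Z(P\rho)+\Psi''(P\rho)^2.$$
Also $\mu\rho\lesssim\lambda t\ll1$ and $\mu^3\rho\simeq\kappa\lambda^2t\le\kappa/\lambda$. Thus (4.4) gives, on $\{\rho>\delta\}$,
$$|P^2\Psi|+|P\Psi|^2/\Psi\lesssim\mu^3\rho^{k-1}\omega^2\lesssim\lambda^{-1}\kappa\rho^{k-2}\omega.$$
As $(\Psi')^2\lesssim\Psi\Psi''$, the right side of (4.7) is at most $\int\Psi''|Zf|^2+C\mathcal I+C\lambda^{-1}\mathcal K$.

Put $\nabla^Hf=\nabla_xf+\Pi\nabla_yf$. Its component along $\nabla_x\rho$ is $Zf$. Its normal component is controlled by (3.1), applied with $(\xi,\xi')=\mathcal J\nabla f$. We obtain
$$\int\rho^{k-2}\omega^3|\nabla^Hf|^2+\int\kappa\rho^k\omega^3|\nabla_x^\perp f|^2\lesssim\mathcal I+\lambda^{-1}\mathcal K.\tag{4.8}$$

**Step 2: the radial derivative.** Fix $y$, so that $\kappa$ is constant, and work in $x$. Write $\partial_\rho f=\langle\nabla_x\rho,\nabla_xf\rangle$ and $\sigma=\rho^{k+1}\omega^4$. Rellich's identity for the field $\sigma\nabla_x\rho$ is
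$$\int(\sigma'-\sigma\tilde\Delta_x\rho)|\partial_\rho f|^2=\int\Big((\sigma'+\sigma\tilde\Delta_x\rho)|\nabla_x^\perp f|^2-2\sigma\operatorname{Hess}_x\rho(\nabla_xf,\nabla_xf)-2\sigma\,\partial_\rho f\,\tilde\Delta_xf\Big).$$
By (4.3),
$$\sigma'-\sigma\tilde\Delta_x\rho=\rho^k\omega^3\big((\tfrac32+O(\lambda t))\omega+4(1-\omega)\big)\ge\rho^k\omega^3.$$
Using (4.3) again and Cauchy–Schwarz,
$$\int\rho^k\omega^3|\partial_\rho f|^2\lesssim\int\rho^k\omega^3|\nabla_x^\perp f|^2+\int\rho^{k+2}\omega^5|\tilde\Delta_xf|^2.$$
Next, $\operatorname{div}_x(\rho^{k-1}\omega^2\nabla_x\rho)\ge\frac12\rho^{k-2}\omega$. Multiplying by $f^2$ and integrating by parts gives the Hardy inequality
$$\int\rho^{k-2}\omega f^2\lesssim\int\rho^k\omega^3|\partial_\rho f|^2.$$

Multiply the last two inequalities by $\kappa$, integrate in $y$, and combine them with (4.8). For large $\lambda$ the term $\lambda^{-1}\mathcal K$ is absorbed. Since $\kappa\rho^2\le1$ and $|\nabla_yf|\le|\nabla^Hf|+|\nabla_xf|$, we get
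$$\mathcal K+\int\kappa\rho^k\omega^3|\nabla f|^2+\int\rho^{k-2}\omega^3|\nabla^Hf|^2\lesssim\mathcal I.\tag{4.9}$$

**Step 3: return to $g$.** With $s=E^{(n-2)/2}$ we have
$$\tilde\Delta(s^{-1}u)=E^{-2}s^{-1}\big(\Delta_gu-u\,s^{-1}\Delta_gs\big).$$
The product volume element satisfies $d\tilde V\simeq E^{2n}dx\,dy$. Together with (4.2) and (4.3), this gives
$$\begin{aligned}
\kappa\rho^{-2}f^2\,d\tilde V&\simeq\lambda t^{-2}F^2\,dx\,dy,\\
\kappa|\nabla f|^2\,d\tilde V&\simeq\lambda|\partial F+O(\lambda)F|^2\,dx\,dy,\\
\rho^{-2}|\nabla^Hf|^2\,d\tilde V&\simeq t^{-2}|TF+O(\lambda t)\partial F+O(\lambda)F|^2\,dx\,dy,\\
|\tilde\Delta_xf|^2\,d\tilde V&\simeq|\Delta_{g,x}F+O(\lambda^2)F|^2\,dx\,dy,
\end{aligned}$$
and likewise in $y$. Since $t^{-2}\ge\lambda^6$, the error terms containing $F$ itself are absorbed. The error $O(\lambda t)\partial F$ is accounted for by the factor $\lambda^{-1}$ in the last term of $\mathcal E$. So (4.9) gives (4.6) for every term of $\mathcal E$ except the one with $\partial^2F$.

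For that term put $w=\rho^{k/2}\omega^{5/2}t$. By (4.2), $|\partial^jw|\lesssim\rho^{k/2}\omega^{5/2-j}t^{1-j}$ for $j\le2$. The $H^2$ estimate for $\Delta_{g,x}+\Delta_{g,y}$, applied to $wF$, gives
$$\iint w^2|\partial^2F|^2\lesssim\iint w^2|(\Delta_{g,x}+\Delta_{g,y})F|^2+\iint\rho^k\big(\omega^3|\partial F|^2+\omega t^{-2}F^2\big).$$
Since $\lambda w^2\le\Psi$, this completes the proof of (4.6).

**Step 4: the rough drifts.** Put
$$\nu(x)=\int\Psi\big(|\partial_yF|^2+|TF|^2\big)dy\simeq\int\Psi|\partial F|^2dy.$$
Then $\|\nu\|_{L^1}\lesssim\mathcal E/\lambda$. Under the integral sign, $\partial_{x^i}$ may be replaced by $T_i$. After one integration by parts in $y$,
$$\partial_{x^i}\nu=\int\Big((T_i\Psi)\big(|\partial_yF|^2+|TF|^2\big)+2\Psi\,TF\cdot T_iTF-2\,\partial_y\!\cdot(\Psi\partial_yF)\,T_iF\Big)dy.$$
For matrix-valued $F$, we sum over the real and imaginary parts of the entries. By (4.2), $|T\Psi|\lesssim\lambda\rho^k\omega^3$ and $|\partial\Psi|\lesssim\rho^k\omega^3/t$. Hence
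$$\|\partial\nu\|_{L^1}\lesssim\iint\rho^k\Big(\lambda\omega^3|\partial F|^2+\big(\omega^4|\partial^2F|+\omega^3t^{-1}|\partial F|\big)|TF|\Big)\lesssim\mathcal E,$$
by Cauchy–Schwarz. Sobolev's inequality gives $\|\nu\|_{L^{n/(n-1)}}\lesssim\mathcal E$.

Write $b_1=b'+b''$, with $b'$ small in $L^{2n}$ and $b''$ bounded. Then
$$\iint\Psi|b_1(x)|^2|\partial F|^2\lesssim\big(\|b'\|_{L^{2n}}^2+\lambda^{-1}\|b''\|_{L^\infty}^2\big)\mathcal E.$$
The same argument with $x$ and $y$ exchanged handles $b_2(y)$. For large $\lambda$, both drift terms are absorbed in (4.6). This proves (4.5). ∎

## 5. Continuation along the diagonal

**Theorem 5.1.** *Let $D_1,D_2$ be drift operators on a coordinate neighbourhood $\mathcal U$ of $p$. Let $W\subset\mathcal U$ be an open set containing a coordinate ball with $p$ on its boundary. Let $F$ be a bisolution on*
$$\{(x,y)\in\mathcal U\times\mathcal U:\ x\ne y,\ \ x\in W\text{ or }y\in W\},$$
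*with $|F|\le Ct^{3/2-n}$ locally in $W\times W$. Then there are a connected open neighbourhood $V$ of $p$, a nonempty open set $V'\subset V\cap W$, and a bisolution $\tilde F$ on $V\times V$ off the diagonal, such that $\tilde F=F$ when $y\in V'$ and*
$$\iint_{V\times V}t^{n-2}|\tilde F|^2\,dx\,dy<\infty.\tag{5.1}$$

*Proof.* Make $g$ Euclidean at $p$ by a linear change of coordinates. Then dilate, translate, and multiply $g$ by a constant. For any prescribed large $\ell$, we can arrange that:

- $|p|=1$ and $\mathcal U\supset B_{30\ell}$;
- $W\supset B((1-10\ell)p,10\ell)\supset B_1$;
- $g$ is as close to $g_0$ in $C^{10}(B_{30\ell})$ as we wish.

In particular (4.1) holds. We will take $V'=B_1$. Every continuation below keeps the original values when $x\in B_1$ or $y\in B_1$, and we keep calling it $F$. Put
$$\mathcal D(R,h)=\{(x,y)\in B_R\times B_R:\ x\neq y,\ \text{ and }\ t>h\text{ or }x\in B_1\text{ or }y\in B_1\}.$$

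**Step 1. There is $h_0=h_0(n)>0$ such that a bisolution on $\mathcal D(3,h_0)$ continues to $B_2\times B_2$ off the diagonal.**

Suppose it is given on $\mathcal D(R,h)$, with $2\le R\le3$ and $h$ small. Take $\lambda=h^{-1/4}$ and $\delta=2he^{\lambda/(R-2h)}$. We apply Lemma 3.4 with $\Theta=\rho$, $K=\{|x|\ge1\}$, and
$$\mathcal O=\{(x,y)\in B_R\times B_R:\ |x|>\tfrac12,\ t<2h,\ \rho>\delta\}\subset\mathcal T_\lambda.$$
On $S$ we have $\delta<\rho\le2hE(x)$, so $|x|<R-2h$ and $|y|<R-h$. This gives the compactness hypothesis. The other hypotheses follow from Lemmas 3.2 and 4.1. Since $\mathcal O\setminus S=\mathcal O\cap\mathcal D(R,h)$, the bisolution extends to $\mathcal D(R,h)\cup\mathcal O$.

By (4.2), this union contains $\mathcal D(R-Ch^{1/4},h/2)$, with $C=C(n)$. Iterate with $h=2^{-j}h_0$. If $h_0$ is small, the total loss of radius is less than one.

**Step 2. For suitable $\ell$, $F$ continues to $\mathcal D(3,h_0)$.**

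Let $X_0,X_1,X_2$ be the balls with centre $(1-\ell)p$ and radii $(1-\epsilon)\ell$, $(1+2\epsilon)\ell$, $3\ell/2$. Let
$$Y_0=B(-6\ell p,\ell),\qquad Y_1=\{4\ell<|y|<8\ell\},\qquad Y_2=\{3\ell<|y|<9\ell\}.$$
By (2.3) and chains of balls, the $Y_j$ have an exponent $\theta'>0$ depending only on $n$. Fix a small $\epsilon=\epsilon(n)$ so that the $X_j$ have an exponent greater than $1-\theta'$. Then fix $\ell\ge18/(\epsilon h_0)$.

We have $X_0,Y_0\Subset W$ and $\overline X_2\cap\overline Y_2=\emptyset$. So Lemma 3.1 continues $F$ to $X_1\times Y_1\supset B_{2\epsilon\ell}\times Y_1$. By unique continuation in $x$ within $B((1-\ell)p,\ell)$, it keeps its values on $B_1\times Y_1$. In the same way $F$ continues to $Y_1\times B_{2\epsilon\ell}$.

Let $\Theta$ be the distance in the conformal model $\{|x|>\frac12\}\cup\{\infty\}$ of hyperbolic space. Explicitly,
$$2\sinh(\Theta/2)=\Xi:=\frac{|x-y|}{\sqrt{(|x|^2-\frac14)(|y|^2-\frac14)}}.$$
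Put
$$K=\{1\le|x|\le4\ell\},\qquad\mathcal O=\{\tfrac12<|x|,|y|<8\ell,\ \ \Xi>2/(\epsilon\ell)\}.$$
For $|x|,|y|\ge1$ we have $\Xi\le\frac43(|x|^{-1}+|y|^{-1})$. So in $\mathcal O$, if one of the two points has norm greater than $4\ell$, the other lies in $B_{2\epsilon\ell}$. Hence $F$ is already defined on $\mathcal O\setminus(K\times K)$.

By Lemma 3.2 and conformal invariance, $\Theta$ splits for $g_0$ on the compact set $(K\times K)\cap\{\Xi\ge2/(\epsilon\ell)\}$. It therefore splits there for $g$, provided $g$ was taken close enough to $g_0$. Lemma 3.4 with $h=\infty$ extends $F$ to $\mathcal O$.

If $1\le|x|,|y|<3$ and $t>h_0$, then $\Xi\ge t/9>2/(\epsilon\ell)$. So $F$ is now defined on $\mathcal D(3,h_0)$. By Step 1 it continues to $B_2\times B_2$ off the diagonal.

**Step 3. A growth inequality.**

The hypothesis and (2.4) give, for each $a<1$,
$$|F|+t|\partial F|\le C_at^{3/2-n}\qquad(|x|\le a,\ 0<t\le\tfrac14).\tag{5.2}$$
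For $R\le3/2$ define the finite quantity
$$m(R,h)=1+\sup\{|F(x,y)|:\ |x|\le R,\ h\le t\le\tfrac14\}.$$
Let $0<\eta\le1/10$, $5/4\le R\le3/2$ and $1<R'<R$. Let $\lambda$ be large, let $\lambda^{-4}\le h\le\lambda^{-3}/5$, and put $h'=64he^{-\lambda(1/R'-1/R)}$. We claim that
$$\iint_{\substack{1-\eta\le|x|\le R'\\ h'\le t\le3h}}t^{k-2}|F|^2\le C_\eta\,\lambda^{16}\exp\Big(\frac{k\lambda}{1-2\eta}-\frac{k\lambda}{R'}\Big)\,m(R,h)^2.\tag{5.3}$$

Take a cutoff $\chi=\chi_0(x)\chi_1(t/h)$ as follows. The factor $\chi_0$ is supported in $1-2\eta<|x|<7/4$ and equals one for $1-\eta\le|x|\le3/2$. The factor $\chi_1$ equals one on $[0,3]$ and zero on $[4,\infty)$.

Apply Proposition 4.2 to $\chi F$ with $\delta=8he^{\lambda/(R-h)}$. This is legitimate because $\omega$ vanishes near the diagonal, so $F$ can be cut off there without changing either side. By (4.2), on the support of $\chi$ we have $\omega=0$ for $|x|\ge R-h$, and $\Psi\le Ce^{k\lambda/(1-2\eta)}t^k$.

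Only the commutators $[D_j,\chi]F$ contribute to the right side of (4.5). They do so in two regions.

- Where $t<3h$, we must have $|x|\le1-\eta$. By (5.2), the integral of $t^k|[D_j,\chi]F|^2$ there is at most $C_\eta\iint(1+|b_1(x)|^2)t^{1/2-n}\le C_\eta$.
- Where $3h\le t\le4h$ and $|x|\le R-h$, (2.4) gives $|F|+h|\partial F|\le Cm(R,h)$. The integral there is at most $C_\eta h^{-4}m(R,h)^2\le C_\eta\lambda^{16}m(R,h)^2$.

On the region of integration in (5.3) we have $\chi=1$ and $\rho\ge\frac12e^{\lambda/R'}t\ge2\delta$, so $\omega\ge1/2$. This proves (5.3).

**Step 4. Two applications of (5.3).**

First take $\eta=1/10$, $\lambda=h^{-1/4}$ and $R'=R-C_0/\lambda$, with $C_0$ so large that $h'\le h/4$. We bound $F$ pointwise for $h/2\le t\le h$. For $19/20\le|x|\le R'-h$ use (5.3) and (2.4), and for $|x|\le19/20$ use (5.2). The result is
$$m(R-Ch^{1/4},h/2)\le\exp(Ch^{-1/4})\,m(R,h).$$
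Iterate, starting from $R=3/2$ and a sufficiently small $h$. Summing the two geometric series gives, for all small $h$,
$$m(5/4,h)\le\exp(Ch^{-1/4}).\tag{5.4}$$

Now apply (5.3) again, with $R=5/4$, $R'=1+\eta$ and $h=\lambda^{-3}/5$. By (5.4), $m(R,h)\le\exp(C\lambda^{3/4})$. Fix $\eta$ so small that
$$\frac{k}{1-2\eta}-\frac{k}{1+\eta}<\frac1{40}.$$
The right side of (5.3) is then at most $Ce^{\lambda/40}$. For large $\lambda$, the number $s=e^{-\lambda/10}$ satisfies $h'\le s$ and $2s\le3h$. Since $n=k+\frac12$, we conclude that for all small $s$,
$$\iint_{\substack{1-\eta\le|x|\le1+\eta\\ s\le t\le2s}}t^{n-2}|F|^2\le Cs^{1/2}s^{-1/4}=Cs^{1/4}.$$
Sum over dyadic $s$, and use (5.2) for $|x|\le1-\eta$. This gives (5.1) with $V=B_{1+\eta}$, which contains $p$. ∎

## 6. From Green operators to a gauge transformation

Let $(M,g)$ be a connected smooth Riemannian manifold without boundary, and let $L$ be admissible on $M$. A *Green operator* for $L$ is a continuous linear map $G:H^{-1}_c(M)\to H^1_{loc}(M)$ such that $LGf=f$ for $f\in H^{-1}_c(M)$ and $GLu=u$ for $u\in H^1_c(M)$. Its transpose is a Green operator for $L^\top$.

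**Lemma 6.1.** *Off the diagonal, $G$ has a continuous kernel $G(x,y)$. Its columns solve $L$ in $x$, its rows solve $L^\top$ in $y$, and locally $|G(x,y)|\le Ct^{3/2-n}$. For every $x\in M$ and every nonempty open $W_0\subset M$,*
$$\{Gf(x):f\in C_c^\infty(W_0)\}=\mathbb C^N.\tag{6.1}$$

*Proof.* Let $B,B'$ be small balls with disjoint closures. By Lemma 2.1 and (2.1), the map $f\mapsto Gf(x)$ is bounded on $L^2(B')$ and is norm-continuous in $x\in B$. This defines $G(x,\cdot)\in L^2(B')$. Its rows are $L^2(B')$ limits of solutions $G^\top\psi_j$, where $\psi_j$ approximates a point mass at $x$. So the rows are solutions, and the kernel is jointly continuous by (2.1). The same argument for $G^\top$ handles the columns.

Put $s=4n/(2n-3)$. Since $H^1_{loc}\subset L^s_{loc}$, the operator $G$ maps $L^{s'}_c$ continuously to $L^s_{loc}$. For $f$ supported in $B(y,t/3)$, (2.1) gives $|Gf(x)|\le Ct^{-n/s}\|f\|_{L^{s'}}$. Thus $\|G(x,\cdot)\|_{L^s(B(y,t/3))}\le Ct^{-n/s}$. Applying (2.1) in $y$ gives $|G(x,y)|\le Ct^{-2n/s}=Ct^{3/2-n}$.

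For smooth $f$, the function $Gf$ is continuous by elliptic regularity. Suppose $c^\top Gf(x)=0$ for all $f\in C_c^\infty(W_0)$. By unique continuation, $c^\top G(x,\cdot)=0$ on the connected set $M\setminus\{x\}$. Let $u=eu_0$, where $e$ is a frame and $u_0$ is smooth, compactly supported, and constant near $x$. Then $Lu\in L^2$ vanishes near $x$, so $c^\top u(x)=c^\top GLu(x)=0$. Since $u(x)$ is arbitrary, $c=0$. ∎

**Theorem 6.2.** *Let $L_1,L_2$ be admissible on $M$, with Green operators $G_1,G_2$. Suppose that on some ball $W_0$ we have $L_1=L_2$, and $G_1f=G_2f$ for all $f\in C_c^\infty(W_0)$. Then there is an invertible $U\in W^{1,2n}_{loc}(M)$ with $L_2U=UL_1$ on $M$. Moreover $G_2f=UG_1f$ on $M$ for all $f\in C_c^\infty(W_0)$.*

*Proof.* Call a connected open set $W\supset W_0$ *good* if it carries an invertible $U\in W^{1,2n}_{loc}(W)$ with $L_2U=UL_1$ and $U=I$ on $W_0$. On a good set, unique continuation gives
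$$G_2f=UG_1f\qquad(f\in C_c^\infty(W_0)).\tag{6.2}$$
By (6.1), this determines $U$ pointwise. So the union $W$ of all good sets is good. We must show that $W=M$.

Suppose not. In a chart around a point of $\partial W$, take the largest ball in $W$ about a nearby point of $W$. It touches $\partial W$ at some point $p$.

*The mixed kernel.* For $x\in W$, the rows of $G_2(x,y)-U(x)G_1(x,y)U(y)^{-1}$ solve $L_2^\top$ in $y\in W\setminus\{x\}$. They vanish for $y\in W_0$ by (6.2), and hence for all such $y$. Therefore
$$H(x,y)=\begin{cases}G_1(x,y)U(y)^{-1},&y\in W,\\ U(x)^{-1}G_2(x,y),&x\in W\end{cases}$$
is well defined for $x\ne y$. Its columns solve $L_1$ in $x$, and its rows solve $L_2^\top$ in $y$.

Fix a ball $W_1\Subset W_0$. Choose a neighbourhood $\mathcal U$ of $p$, disjoint from $W_1$, on which $L_j$ and $L_j^\top$ have frames $e_j$ and $e_j'$. Apply Theorem 5.1 to
$$F=e_1(x)^{-1}H(x,y)\,e_2'(y)^{-\top}.$$
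We obtain a kernel on $V\times V$ off the diagonal, again called $H$, that solves the same two equations. It equals $G_1(x,y)U(y)^{-1}$ for $y\in V'$, and $\iint t^{n-2}|H|^2<\infty$.

*The singularity is a monopole.* We use test functions $v=e_1'v_0$ with $v_0\in C_c^\infty(V;\mathbb C^N)$. For these, $L_1^\top v\in L^{2n}$. For almost every $y$ we have $\int t^{n-2}|H|^2dx<\infty$. For such $y$ put
$$\Lambda_y(v)=\int_V(L_1^\top v)(x)^\top H(x,y)\,dV_g(x).$$
This converges absolutely by Cauchy–Schwarz, because $t^{2-n}$ is locally in $L^{n/(n-1)}$ as a function of $x$.

Let $\chi_\epsilon$ be a standard cutoff, supported in $B(y,\epsilon)$ and equal to one near $y$. Since $H(\cdot,y)$ is a solution away from $y$, we have $\Lambda_y(v)=\Lambda_y(\chi_\epsilon v)$. Suppose $v(y)=0$. Then $|v_0|\le Ct$, and Lemma 2.1 gives $|L_1^\top(\chi_\epsilon v)|\le C(\epsilon^{-1}+|b|)$ with $b\in L^{2n}$. Hence
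$$|\Lambda_y(v)|^2\le C\int_{t<\epsilon}t^{n-2}|H|^2dx\cdot\int_{t<\epsilon}t^{2-n}\big(\epsilon^{-2}+|b|^2\big)dx.$$
As $\epsilon\to0$, the first factor tends to zero and the second stays bounded. So $\Lambda_y(v)$ depends only on $v(y)$. That is, there is a matrix $\Phi(y)$ with
$$\Lambda_y(v)=v(y)^\top\Phi(y).$$

Take $v_0$ constant near the closure of an open set $V''\Subset V$. Then $L_1^\top v$ vanishes near $\overline{V''}$, so $y\mapsto\Lambda_y(v)^\top$ solves $L_2^\top$ on $V''$. It follows that $\Phi\in W^{1,2n}_{loc}(V)$. With the same $v$, the identity $G_1^\top L_1^\top v=v$ shows that $\Phi=U^{-1}$ on $V'$.

Exchanging the variables gives $\Phi'\in W^{1,2n}_{loc}(V)$ such that, for $u=e_2u_0$ with $u_0\in C_c^\infty(V;\mathbb C^N)$,
$$\int_VH(x,y)(L_2u)(y)\,dV_g(y)=\Phi'(x)u(x).$$

*The gauge extends.* The double integral of $(L_1^\top v)(x)^\top H(x,y)(L_2u)(y)$ converges absolutely, again by Cauchy–Schwarz. Fubini's theorem gives
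$$\int v^\top\Phi L_2u\,dV_g=\int(L_1^\top v)^\top\Phi'u\,dV_g.$$
Our test functions are dense in $H^1_c(V)$, so $\Phi L_2=L_1\Phi'$ on $V$. For a smooth scalar function $\chi$ we have $[[L_j,\chi],\chi]=-2|d\chi|^2$. Taking this double commutator gives $\Phi=\Phi'$.

For $f\in C_c^\infty(W_1)$, the function $\Phi G_2f-G_1f$ solves $L_1$ on $V$ and vanishes on $V'$. So it vanishes on $V$. By (6.1), $\Phi$ is invertible on $V$. By (6.1) and (6.2), $\Phi^{-1}=U$ on all of $V\cap W$. Thus $W\cup V$ is good. Since $p\in V\setminus W$, this is a contradiction. ∎

## 7. Proofs of the main results

### Reduction to Theorem 6.2

Write $\Gamma=O\cap\partial\Omega$ with $O\Subset\mathcal M$ open. Let $\tilde\Omega$ be the component of $\Omega\cup O$ that contains $\Omega$, and put $\Omega_e=\tilde\Omega\setminus\overline\Omega$. Then $\tilde\Omega=\Omega\cup\Gamma\cup\Omega_e$ and $\Gamma\subset\overline{\Omega_e}$.

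**Proposition 7.1.** *Let $L_1,L_2$ be admissible on $\tilde\Omega$, with $\alpha_j,\beta_j\in L^{2n}(\tilde\Omega)$ and $q_j\in L^{2n/3}(\tilde\Omega)$. Suppose their coefficients agree on $\Omega_e$, and their restrictions to $\Omega$ have the same local Cauchy data. Let $\overline B\subset\Omega_e$ be a small closed ball and put $M=\tilde\Omega\setminus\overline B$. Then there is an invertible $U\in W^{1,2n}_{loc}(M)$ with $L_2U=UL_1$ on $M$ and $U=I$ on $M\setminus\Omega$.*

*Proof.* The lower-order terms are compact, so $L_j:H^1_0(\tilde\Omega)\to H^{-1}(\tilde\Omega)$ is Fredholm of index zero. By unique continuation, restriction to $B$ is injective on $\ker L_j$ and on $\ker L_j^\top$. Choose families $f_i,f_i'\in C_c^\infty(B)$ dual to bases of these two kernels, and put
$$R_ju=\sum_i\Big(\int u\cdot f_i\Big)f_i'.$$
If $(L_j+R_j)u=0$, pairing with $\ker L_j^\top$ gives $\int u\cdot f_i=0$ for all $i$. Then $u\in\ker L_j$, and so $u=0$. Thus $L_j+R_j$ is invertible.

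By the analytic Fredholm theorem, some $R=zR_1+(1-z)R_2$ makes both $L_1+R$ and $L_2+R$ invertible. The kernel of $R$ is supported in $B\times B$. So $G_j=(L_j+R)^{-1}$ is a Green operator for $L_j$ on the connected manifold $M$.

Let $f\in C_c^\infty(\Omega_e)$ and $u_1=G_1f$. Then $u_1|_\Omega\in H^1_\Gamma$ solves $L_1$. Let $u_2$ be the $L_2$-solution in $\Omega$ with the same Cauchy data, extended by $u_1$ outside $\Omega$. Since $u_2-u_1\in H^1_0(\Omega)$, we have $u_2\in H^1_0(\tilde\Omega)$. Equality of the Neumann data gives $(L_2+R)u_2=f$. Hence $G_1f=G_2f$ on $\Omega_e$.

Apply Theorem 6.2 with a ball $W_0\subset\Omega_e\cap M$. By (6.1), $U=I$ on $\Omega_e\cap M$. By continuity, $U=I$ on $\Gamma$ as well. ∎

### Proof of Theorem 1

Extend $A_j,Q_j$ by zero and apply Proposition 7.1. For smooth scalar $\chi$,
$$[L_{A,Q},\chi]u=-2\langle d\chi,du+Au\rangle-(\Delta_g\chi)u.$$
Taking the commutator of $L_2U=UL_1$ with $\chi$ therefore gives
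$$dU=UA_1-A_2U.$$
It follows that $U^{-1}L_{A_2,Q_2}U=L_{A_1,U^{-1}Q_2U}$. Hence $Q_1=U^{-1}Q_2U$.

The functions $\log|U^{\pm1}|$ have gradients bounded by $C(|A_1|+|A_2|)\in L^{2n}(\Omega)$. By Morrey's inequality on the Lipschitz domain $\Omega$, they are bounded. Thus $U^{\pm1}\in W^{1,2n}(\Omega)$.

If $A_1=A_2$, then $|d(U-I)|\le C|A_1||U-I|$. So the oscillation of $\log(|U-I|^2+\epsilon)$ on $\overline\Omega$ is bounded independently of $\epsilon>0$. Since $U=I$ on $\Gamma$, letting $\epsilon\to0$ gives $U=I$. ∎

### Proof of Corollary 2

(1) This is Theorem 1 with $N=1$, because $U^{-1}dU$ is closed.

(2) We first recall why $\gamma_1=\gamma_2$ on $\Gamma$. Suppose, say, that $\gamma_1-\gamma_2\ge c>0$ near the closure of a nonempty open set $\Gamma'\subset\Gamma$. Take an $H^1$-orthonormal sequence $u_m\in H^1_{\Gamma'}$ of real $\gamma_1$-solutions. Then $u_m\to0$ in $L^2$. By Caccioppoli's inequality, $\nabla u_m\to0$ in $L^2$ outside any neighbourhood of $\overline{\Gamma'}$. So $\int(\gamma_1-\gamma_2)|\nabla u_m|^2>0$ for large $m$. But equality of the data and Dirichlet's principle give $\int\gamma_1|\nabla u_m|^2\le\int\gamma_2|\nabla u_m|^2$, a contradiction.

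Extend $\log\gamma_1$ to a function in $W^{1,2n}(\tilde\Omega)$, and put $\gamma_2=\gamma_1$ on $\Omega_e$. Then $\log\gamma_2\in W^{1,2n}(\tilde\Omega)$ too. The operators
$$L_j=-\gamma_j^{-1/2}\operatorname{div}\gamma_j\nabla\gamma_j^{-1/2}$$
are admissible, with $\alpha_j=\beta_j=-\frac12\nabla\log\gamma_j$ and $q_j=|\alpha_j|^2$. They have the same local Cauchy data, because $\gamma_1=\gamma_2$ on $\Gamma$.

Proposition 7.1 gives $L_2U=UL_1$. Here $[L_j,\chi]=[-\Delta_g,\chi]$, so $dU=0$ and $U=1$. Thus $\gamma_1^{1/2}$ and $\gamma_2^{1/2}$ solve the same equation on $M$ and agree on $\Omega_e$. By unique continuation they are equal.

(3) Extend $b_j$ by zero and apply Proposition 7.1 to $L_j=-\Delta_g+b_j\cdot\nabla$. Since $L_11=0$, the function $U$ solves $L_2$. So does the constant $1$, and the two agree on an open set. Hence $U=1$ and $b_1=b_2$. ∎

### Proof of Corollary 3

The products lie in $L^{2n/(2n-3)}(\Omega)$ by Sobolev's inequality. Let $f$ belong to the dual space $L^{2n/3}(\Omega)$ and annihilate all of them. We compare the two systems
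$$\begin{pmatrix}L_1^\top&0\\0&L_2\end{pmatrix},\qquad\begin{pmatrix}L_1^\top&f\\0&L_2\end{pmatrix}.$$
Both have the form $L_{A,Q}$ with $N=2$ and the same $A$.

Let $\mathfrak a_1$ be the form of $L_1$. By Gårding's inequality, the map $w\mapsto\mathfrak a_1(\cdot,w)$ from $H^1_0(\Omega)$ to $(H^1_\Gamma)^*$ has closed range. The annihilator of this range consists of the solutions of $L_1$ in $H^1_\Gamma$. So for each solution $u_2\in H^1_\Gamma$ of $L_2$, there is $w\in H^1_0(\Omega)$ with
$$\mathfrak a_1(v,w)=\int_\Omega fu_2v\,dV_g\qquad\text{for all }v\in H^1_\Gamma.$$
Then $(w_1,u_2)$ solves the first system exactly when $(w_1-w,u_2)$ solves the second, and the two have the same Cauchy data. By the last statement of Theorem 1, the two potentials are equal. Hence $f=0$. ∎

## References

[BLU] L. Busch, T. Liimatainen, G. Uhlmann, *Density of products of solutions and the linearized Calderón problem in an analytic background*, arXiv:2610.19288.

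[CJLT1] L. Chen, Y. Jiang, H. Liu, L. Tao, *Determining Schrödinger potentials on Riemannian manifolds*, arXiv:2609.18711.

[CJLT2] L. Chen, Y. Jiang, H. Liu, L. Tao, *Determining $W^{1,n}$ conductivities for Calderón's problem in $\mathbb R^n$*, arXiv:2610.01529.

[CT] F. Chung, L. Tzou, *Partial data inverse problem with $L^{n/2}$ potentials*, Trans. Amer. Math. Soc. Ser. B 7 (2020).

[DKSU1] D. Dos Santos Ferreira, C. Kenig, J. Sjöstrand, G. Uhlmann, *Determining a magnetic Schrödinger operator from partial Cauchy data*, Comm. Math. Phys. 271 (2007).

[DKSU2] D. Dos Santos Ferreira, C. Kenig, J. Sjöstrand, G. Uhlmann, *On the linearized local Calderón problem*, Math. Res. Lett. 16 (2009).

[GT] C. Guillarmou, L. Tzou, *Calderón inverse problem with partial data on Riemann surfaces*, Duke Math. J. 158 (2011).

[Ha] B. Haberman, *Unique determination of a magnetic Schrödinger operator with unbounded magnetic potential from boundary data*, arXiv:1512.01580.

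[Hö] L. Hörmander, *Linear Partial Differential Operators*, Springer, 1963.

[IUY] O. Imanuvilov, G. Uhlmann, M. Yamamoto, *The Calderón problem with partial data in two dimensions*, J. Amer. Math. Soc. 23 (2010).

[KnS] K. Knudsen, M. Salo, *Determining nonsmooth first order terms from partial boundary measurements*, Inverse Probl. Imaging 1 (2007).

[KS] C. Kenig, M. Salo, *Recent progress in the Calderón problem with partial data*, arXiv:1302.4218.

[KSU] C. Kenig, J. Sjöstrand, G. Uhlmann, *The Calderón problem with partial data*, Ann. of Math. 165 (2007).

[KU1] K. Krupchyk, G. Uhlmann, *Uniqueness in an inverse boundary problem for a magnetic Schrödinger operator with a bounded magnetic potential*, arXiv:1206.4727.

[KU2] K. Krupchyk, G. Uhlmann, *The Calderón problem with partial data for conductivities with 3/2 derivatives*, arXiv:1508.07102.

[OA1] OpenAI, *Smooth anisotropic uniqueness in the Calderón problem from one boundary patch*, preprint (2026), github.com/openai/math.

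[OA2] OpenAI, *Determination of a metric and a unitary connection from one boundary patch*, preprint (2026), github.com/openai/math.

[OA3] OpenAI, *Nonuniqueness for bounded measurable scalar conductivities in three dimensions*, preprint (2026), github.com/openai/math.

[PV] F. Planchon, L. Vega, *Bilinear virial identities and applications*, Ann. Sci. Éc. Norm. Supér. 42 (2009).

[S] S. Selim, *Partial data inverse problems for magnetic Schrödinger operators with potentials of low regularity*, arXiv preprint, October 2022.

[UW] G. Uhlmann, Y. Wang, *The partial data Calderón problem in dimension three*, arXiv:2606.10247.

[Z] V. Zahariuta, *Separately analytic functions, generalizations of Hartogs' theorem, and envelopes of holomorphy*, Math. USSR-Sb. 30 (1976).
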